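\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\def\R{\mathbb R}
\def\D{\Delta}
\def\e{\epsilon}
\def\la{\langle}
\def\ra{\rangle}
\def\p{\partial}
\def\ls{\lesssim}
\def\cD{\mathcal D}
\def\cI{\mathcal I}
\def\cJ{\mathcal J}
\def\cN{\mathcal N}
\def\cW{\mathcal W}
\def\cX{\mathcal X}
\def\fd{\mathfrak d}
\def\fm{\mathfrak m}
\def\fn{\mathfrak n}
\def\Hc{H^s_{\mathrm{comp}}}
\def\Hl{H^{s-r}_{\mathrm{loc}}}

\begin{document}

\title[Singular symbols and Newton polygons]{Sobolev estimates for operators with singular symbols:\\ arbitrary degeneracies in codimension one}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the critical $L^2$-Sobolev exponent of the paired Lagrangian class $I^{p,l}(\D,C)$, for all $p,l$ and every canonical relation $C$ that meets the diagonal cleanly in codimension one. It is read off from a Newton polygon. We also prove endpoint estimates, which extend a theorem of Felea, Greenleaf and Pramanik from three families of folds to projections of any finite type. The same argument gives the optimal decay exponent for oscillatory integral operators with corank one singularities in every dimension, and proves, with no $\e$ loss, conjectures of Greenleaf and Seeger on Morin singularities.
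\end{abstract}

\maketitle

\section{Introduction}

We study the loss of derivatives for operators whose kernels carry both a pseudodifferential and a Fourier integral singularity, when the Fourier integral part is allowed to degenerate in an arbitrary way. We first recall what is known about these operators and about degenerate Fourier integral operators (FIOs) on their own.

\subsection{Operators with singular symbols}
Let $Y$ be a manifold of dimension $n$, let $\D$ be the diagonal in $(T^*Y\setminus0)^2$, and let $C$ be a homogeneous canonical relation meeting $\D$ cleanly in codimension one. An operator in the class $I^{p,l}(\D,C)$ of \cite{MU,GuU} is pseudodifferential of order $p+l$ on $\D\setminus C$ and an FIO of order $p$ on $C\setminus\D$. Examples include fractional integrals along curves and the normal operators of seismic imaging in the presence of fold caustics.

Felea, Greenleaf and Pramanik \cite[Thm.~1.1]{FGP} proved that $A\in I^{p,l}(\D,C)$ maps $\Hc$ to $\Hl$ with
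\begin{equation}\label{fgp}
r=\begin{cases}p+\frac16,&l<-\frac12,\\ p+\frac16+\e,&l=-\frac12,\\ p+\frac{l+1}3,&-\frac12<l<\frac12,\\ p+l,&l\ge\frac12,\end{cases}
\end{equation}
for three families of relations: a cubic model, and those of single source and marine imaging. In each, $C$ is a two-sided fold whose fold surface is $\D\cap C$. Their proof depends on explicit phase functions, and they point out that a general pair with this geometry has no normal form.

Sharp estimates are also known when $C$ is a flowout or a local canonical graph; see \cite{GrU} and \cite[Thm.~4.1]{FGP}. For fractional integrals along general families of curves of finite type, Greenblatt \cite{Gb2} and Street \cite{St} found the optimal smoothing when $l$ is close to $\frac12$; see also \cite{CNSW,Cu}.

\subsection{Corank one singularities}\label{ss-corank}
Since $I^p(C)\subset I^{p,l}(\D,C)$, a result for all $l$ must include the sharp estimates for FIOs. We use the invariants of \cite[\S\S2--3]{GS4}.

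Suppose that the projections $\pi_L,\pi_R$ of a canonical relation have corank at most one at $c$. This is automatic for $c\in\D\cap C$. Let $\fd=\det d\pi_L$, which equals $\det d\pi_R$ up to a nonvanishing factor. Let $V_L,V_R$ be nonvanishing \emph{kernel fields} on $C$, that is, $d\pi_L(V_L)$ and $d\pi_R(V_R)$ are divisible by $\fd$. The \emph{type} of $\pi_L$ at $c$ is the least $k$ with $V_L^k\fd(c)\ne0$, and similarly for $\pi_R$. Folds have type one, and the Morin singularity $S_{1_k,0}$ has type $k$.

The \emph{Newton polygon} $\cN(c)$ is the convex hull of the quadrants $(j_1,j_2)+[0,\infty)^2$ such that some product of $j_1-1$ factors $V_R$ and $j_2-1$ factors $V_L$, applied to $\fd$, is nonzero at $c$. It may be empty, and it does not depend on the choice of kernel fields. Let $(t_c,t_c)$ be the point where its boundary meets the diagonal, with $t_c=\infty$ if it is empty.

The estimates for FIOs reduce \cite{GS1} to the decay of the $L^2$ norm of
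\begin{equation}\label{oio}
\mathcal T_\lambda f(x)=\int_{\R^n}e^{i\lambda\Phi(x,y)}a(x,y)f(y)\,dy,\qquad a\in C_0^\infty(\R^{2n}).
\end{equation}
For $n=1$ the decay is $\lambda^{-1/(2t_c)}$, by Phong and Stein \cite{PS}, Rychkov \cite{R} and Greenblatt \cite{Gb1}. The polygon also governs FIOs in the plane, up to $\e$ (Seeger \cite{Se}; see \cite[Thm.~3.1]{GS4}).

In higher dimensions, the sharp general results known to us concern low types. They cover two-sided folds \cite{MT}, one-sided folds \cite{GS1,Co}, one-sided cusps \cite{GS2}, two-sided type two \cite{CC,GS3}, and one-sided type three with a simple drop of rank \cite{GS3}. Greenleaf and Seeger \cite{GS3} conjectured that
\begin{equation}\label{conj}
\|\mathcal T_\lambda\|\ls\lambda^{-\frac{n-1}2-\frac1{2k+2}}
\end{equation}
whenever one projection has $S_{1_k,0}$ singularities, and proved this for $k\le3$.

\subsection{Main results}
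For $l<\frac12$ put
\begin{equation}\label{gamma}
\gamma(l)=\max_{(j_1,j_2)\in\cN(c)}\ \min\Big\{\frac1{2\max(j_1,j_2)},\ \frac{\frac12-l}{j_1+j_2}\Big\},
\end{equation}
with $\gamma(l)=0$ if $\cN(c)$ is empty. Define
\[
r_c=p+\tfrac12-\gamma(l)\quad(l<\tfrac12),\qquad r_c=p+l\quad(l\ge\tfrac12).
\]

\begin{theorem}\label{main}
Let $C$ meet $\D$ cleanly in codimension one, and let $c\in\D\cap C$. The following hold for every sufficiently small conic neighborhood $\Gamma$ of $c$, all real $p,l,s$, and operators $A\in I^{p,l}(\D,C)$ with $WF'(A)\subset\Gamma$.
\begin{enumerate}[(a)]
\item If $r>r_c$, every such $A$ maps $\Hc$ to $\Hl$.
\item If $r<r_c$, some such $A$ does not.
\item The value $r=r_c$ is allowed in \textup{(a)} if $l>\frac12$. It is also allowed if $\cN(c)$ is nonempty and
\[
l>-\frac{\min(j_1,j_2)}{2\max(j_1,j_2)}
\]
for some point of $\cN(c)$ at which $j_1+j_2$ takes its least value $m$. In that case $r_c=\max\big(p+l,\ p+\frac12-\frac{1-2l}{2m}\big)$.
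\end{enumerate}
\end{theorem}

In particular, the endpoint holds for all $l\ge0$ as soon as $\cN(c)$ is nonempty. When a projection has finite type we obtain endpoint estimates for negative $l$ as well. For $1\le k\le k'\le\infty$ with $k<\infty$, let
\[
\kappa=\frac12\Big(1+\frac1k+\frac1{k'}\Big)^{-1}.
\]
We say that \emph{the types are at most $(k,k')$} if one projection has type at most $k$ and the other has type at most $k'$. For $k'=\infty$ nothing is assumed about the second projection.

\begin{theorem}\label{types}
In the setting of Theorem \ref{main}, suppose that the types at $c$ are at most $(k,k')$. Then $A:\Hc\to\Hl$ with
\[
r=\begin{cases}
p+\kappa,&l<-\frac12,\\
p+\kappa+\frac{\kappa(2l+1)}{k'},&-\frac12\le l<-\frac1{2k+2},\\
p+\frac12-\frac{1-2l}{2k+4},&-\frac1{2k+2}\le l<\frac12,\\
p+l,&l\ge\frac12,
\end{cases}
\]
except that an arbitrary $\e>0$ is added to $r$ if $l=-\frac12$ and $k'<\infty$, or if $l=-\frac1{2k+2}$ and $k<k'$.
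\end{theorem}

\begin{theorem}\label{osc}
Let $\Phi$ be real and smooth, with $\operatorname{rank}\Phi_{xy}\ge n-1$ at a point. Let $c$ be the corresponding point of $\{(x,\Phi_x;y,-\Phi_y)\}$, and let the amplitude in \eqref{oio} be supported sufficiently near that point. Then for $\lambda\ge1$:
\begin{enumerate}[(a)]
\item $\|\mathcal T_\lambda\|\ls_\e\lambda^{-\frac{n-1}2-\frac1{2t_c}+\e}$ for every $\e>0$, and $\frac1{2t_c}$ cannot be replaced by a larger number for all amplitudes.
\item If the types at $c$ are at most $(k,k')$, then $\|\mathcal T_\lambda\|\ls\lambda^{-\frac n2+\kappa}$.
\end{enumerate}
\end{theorem}

\noindent{\bf Remarks.}
\begin{enumerate}[1.]
\item For $k=k'=1$, Theorem \ref{types} is \eqref{fgp}. So \eqref{fgp} holds near $\D\cap C$ for every two-sided fold, with no condition on the position of the fold surface. For general $k,k'$ the exponents of Theorem \ref{types} equal $r_c$, and hence are sharp, when $\cN(c)$ is generated by $(1,k+1)$ and $(k'+1,1)$ or is the mirror image of that polygon. For $k'=\infty$ the second point is omitted.

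\item Theorem \ref{osc}(b) with $k'=\infty$ is \eqref{conj}, for all $k$ and without the Morin hypothesis. By the reduction of \cite{GS1}, FIOs whose types are at most $(k,k')$ lose at most $\kappa$ derivatives. This settles two conjectures recorded in \cite[\S2.3]{GS4}. Variable coefficient perturbations of averages over a nondegenerate curve in $\R^d$ gain $\frac1d$ derivatives (take $k=k'=d-2$). X-ray transforms for well-curved line complexes gain $\frac1{2d-2}$ derivatives (take $k=d-2$, $k'=\infty$). These were known for $d\le4$ and $d\le5$, respectively.

\item The endpoint $r=r_c$ can fail, as it does for the cubic model at $l=-\frac12$ \cite[\S3]{FGP}. We do not decide exactly when it holds outside the cases of Theorems \ref{main}(c) and \ref{types}. Nor do we remove the $\e$ from Theorem \ref{osc}(a) for a general polygon, which is known to be possible when $n=1$.

\item The earlier proofs cut the amplitude according to the size of $\fd$ and its derivatives. For higher types such cutoffs become finer than the uncertainty principle allows. We cut instead with operators built from the commutators of two evolution equations. Two-parameter scalings of commutators appear in \cite{Se,TW}. Selecting a dominant commutator, and the adapted coordinates of \S\ref{s-sharp}, are familiar from subelliptic theory \cite{FP,Ho2,N}. We also use Kato's positive commutator argument \cite{K}, and the passage from one-sided to two-sided estimates by a $T^*T$ argument, which is due to Greenleaf and Seeger \cite{GS1,GS2}.
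\end{enumerate}

\subsection{Layout of the paper}
In \S\ref{s-back} we reduce to a semiclassical model and express $\cN(c)$ through Poisson brackets. The lower bounds are proved in \S\ref{s-sharp}. The decomposition on which all the upper bounds rest is constructed in \S\ref{s-decomp}. It is applied to the model in \S\ref{s-model}, and refined in \S\ref{s-end} to reach the endpoints. The theorems are deduced in \S\ref{s-proofs}.

\section{Background}\label{s-back}

Throughout, $\lambda\ge1$, $h=1/\lambda$ and $\la t\ra=(1+t^2)^{1/2}$. Norms are $L^2$ norms or operator norms. We fix a real $\chi\in C_0^\infty((-1,1))$ equal to $1$ on $[-\frac12,\frac12]$. We write $e^W=e^W(x,hD)$ for the Weyl quantization of $e\in S(1)$. We use the standard semiclassical calculus, including Egorov's theorem and the functional calculus \cite{DS,Z}.

\subsection{The model operators}
Let $\varphi(t,x,y)$ be real and smooth near a point $(0,x_0,y_0)\in\R\times\R^n\times\R^n$ at which
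\begin{equation}\label{phase}
\det\varphi_{xy}\ne0,\qquad\varphi_t=0,\qquad d_{x,y}\varphi_t\ne0.
\end{equation}
It parametrizes $C_\varphi=\{(x,\varphi_x;y,-\varphi_y):\varphi_t=0\}$, with a base point $c$.

For $0<\tau\le1$, an \emph{amplitude at scale $\tau$} is a function $b$, supported in a fixed small neighborhood $\Omega$ of $(0,x_0,y_0)$, such that
\[
|\p_t^j\p_{x,y}^\beta b|\ls_{j,\beta,N}\tau^{-j}\la t/\tau\ra^{-N}\quad\text{for all }j,\beta,N.
\]
Put
\[
V_b(t)f(x)=\lambda^{n/2}\int e^{i\lambda\varphi(t,x,y)}b(t,x,y)f(y)\,dy,\qquad T_b=\int V_b(t)\,dt.
\]
H\"ormander's theorem \cite{Ho1} gives $\|V_b(t)\|\ls\la t/\tau\ra^{-N}$, so
\begin{equation}\label{triv}
\|T_b\|\ls\tau.
\end{equation}
The adjoint $T_b^*$ has the same form, with phase $-\varphi(t,y,x)$ and with $\pi_L$ and $\pi_R$ interchanged.

Define $q$ by $q(t,x,\varphi_x)=\varphi_t$, extend it to a real function in $C_0^\infty(\R^{1+2n})$, and let $Q(t)=q(t,\cdot)^W$. For $e\in S(1)$ we have
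\begin{equation}\label{comp}
e^WV_b(t)=V_{b\,e(x,\varphi_x)}(t)+O(h\la t/\tau\ra^{-N}).
\end{equation}
Consequently
\begin{equation}\label{evol}
(D_t-\lambda Q(t))V_b(t)=O(\tau^{-1}\la t/\tau\ra^{-N}).
\end{equation}

\subsection{Brackets}
A \emph{word} $w$ is a nonempty string in the letters $1,2$. It has length $|w|$, and degree $\deg w=(j_1,j_2)$ if the letter $\nu$ occurs $j_\nu$ times. We write $\delta^w=\delta_1^{j_1}\delta_2^{j_2}$, and $1^k2$ for $k$ ones followed by a two. With $\omega$ dual to $t$, set
\begin{equation}\label{Z}
\begin{aligned}
z_1&=\omega-q,& z_2&=\omega,& z_{\nu w}&=\{z_\nu,z_w\},\\
Z_1&=D_t-\lambda Q(t),& Z_2&=D_t,& Z_{\nu w}&=i[Z_\nu,Z_w].
\end{aligned}
\end{equation}
For $|w|\ge2$ the function $z_w$ does not depend on $\omega$, and $Z_w=\lambda(z_w+O(h))^W$. We identify $C_\varphi$ with $\{z_1=z_2=0\}$ by $(t,x,y)\mapsto(t,0,x,\varphi_x)$.

\begin{lemma}\label{brackets}
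$\cN(c)$ is the convex hull of the quadrants $\deg w+[0,\infty)^2$ with $z_w(c)\ne0$. The type of $\pi_R$ is the least $k$ with $z_{1^{k+1}2}(c)\ne0$, and that of $\pi_L$ is the least $k$ with $z_{2^{k+1}1}(c)\ne0$.
\end{lemma}

\begin{proof}
Let $\Psi_t(y,-\varphi_y)=(x,\varphi_x)$. The two projections are the restrictions to $C_\varphi$ of the maps $(x,\xi)$ and $\Psi_t^{-1}(x,\xi)$. The first is constant along $H_{z_2}=\p_t$. By Hamilton--Jacobi theory the second is constant along $H_{z_1}$. Also $\fd$ is a nonvanishing multiple of $\p_tq=z_{12}$. If $z_{12}(c)\ne0$ there is nothing more to prove.

Otherwise, since $dz_1$ and $dz_2$ are independent, choose vector fields with $W_1z_1=W_2z_2=0$ and $W_1z_2=W_2z_1=1$. Then
\[
V_R=H_{z_1}-z_{12}W_1,\qquad V_L=H_{z_2}-z_{21}W_2
\]
are tangent to $C_\varphi$ and are nonvanishing kernel fields. On $C_\varphi$ we have $V_Rz_w=z_{1w}$ and $V_Lz_w=z_{2w}$ modulo $\fd$. By induction on $j_1+j_2$, the $z_w$ with $\deg w\le(j_1,j_2)$ therefore generate the same ideal as the derivatives of $\fd$ with at most $j_1-1$ factors $V_R$ and at most $j_2-1$ factors $V_L$. Finally, a bracket of degree $(k+1,1)$ is $0$ or $\pm z_{1^{k+1}2}$, and symmetrically.
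\end{proof}

\subsection{Oscillatory representation of $I^{p,l}(\D,C)$}

\begin{lemma}\label{normal}
If $C$ meets $\D$ cleanly in codimension one, then near $c\in\D\cap C$
\[
C=\{(x,\varphi_x;\varphi_\eta,\eta):\varphi_t=0\},
\]
where $\varphi(t,x,\eta)$ is homogeneous of degree one in $\eta$, satisfies \eqref{phase}, and has $\varphi(0,x,\eta)=x\cdot\eta$.
\end{lemma}

\begin{proof}
The map $(x,\xi;y,\eta)\mapsto(x,\eta;\xi-\eta,y-x)$ carries $\D$ to the zero section of $T^*\R^{2n}$ and $C$ to a Lagrangian. On the base choose coordinates $u=(u_1,u')$, homogeneous of degree one in $\eta$, in which $\D\cap C$ is $\{u_1=0\}$. The dual variables $v$ are homogeneous of degree zero.

The space $T_cC$ contains $\{v=0,\,u_1=0\}$, so it lies in $\{v'=0\}$. By cleanness it does not lie in $\{v=0\}$. Hence $(v_1,u')$ are coordinates on $C$, and $\D\cap C=\{v_1=0\}$ there. Since $C$ is conic, $u\cdot dv=0$ on it. So the function $H(v_1,u')=u'\cdot v'$ on $C$ satisfies $dH=v'\cdot du'-u_1\,dv_1$, and it vanishes to second order at $v_1=0$. Take $\varphi=x\cdot\eta+tu_1+H(t,u')$.
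\end{proof}

The function $\varphi-y\cdot\eta+t\sigma$, with phase variables $(\eta,t|\eta|;\sigma)$, parametrizes $C$ when $\sigma$ is set equal to zero, and $\D$ when $\sigma$ is a phase variable. It is thus a multiphase function for $(C,\D)$. Any multiphase function can be used to represent the paired Lagrangian class \cite{GuU,Me}; see \cite[\S\S2.2--2.3]{FGP}. So, modulo a pseudodifferential operator of order $p+l$, each $A\in I^{p,l}(\D,C)$ microsupported near $c$ has the kernel
\begin{equation}\label{rep}
\int e^{i(\varphi(t,x,\eta)-y\cdot\eta+t\sigma)}a(t,x,y,\eta,\sigma)\,d\sigma\,dt\,d\eta,
\end{equation}
where
\[
|\p^\alpha_{t,x,y}\p_\eta^\beta\p_\sigma^ja|\ls\la\eta\ra^{p+\frac12-|\beta|}\la\sigma\ra^{l-\frac12-j}.
\]
Here $a$ is supported where $|\sigma|\le|\eta|$ and $(t,x,\eta/|\eta|)$ is near the base point. Conversely, such kernels belong to the class. A summand in $I^p(C)$ is covered by \eqref{rep}, with $a$ compactly supported in $\sigma$. Expanding in a Fourier series in $y$, we may assume that $a$ does not depend on $y$.

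Decompose $a$ into pieces with $|\eta|\approx\lambda$ and $\la\sigma\ra\approx1/\tau$. Here $\tau$ is dyadic, and $\lambda$ runs through a geometric progression of ratio close to $1$. Integrating out $\sigma$ gives $A=\sum_\lambda A_\lambda$ with
\begin{equation}\label{dyadic}
A_\lambda=\lambda^{p+\frac12}\sum_{\lambda^{-1}\ls\tau\le1}\tau^{-l-\frac12}\,T_{b_\tau}\mathcal F_\lambda,
\qquad\mathcal F_\lambda f(y)=\lambda^{n/2}\hat f(\lambda y).
\end{equation}
The $b_\tau$ are amplitudes at scale $\tau$, uniformly in $\lambda$ and $\tau$. For $\tau<1$ the identity $e^{it\sigma}=\sigma^{-1}D_te^{it\sigma}$ shows that
\begin{equation}\label{cancel}
b_\tau=\tau\,\p_tb'+\tau\,b'',\qquad b',b''\text{ amplitudes at scale }\tau.
\end{equation}

The relations $C_\varphi$ and $C$ differ by a canonical transformation on the right, so they have the same polygon and types. Since $|\varphi_x|\approx|\eta|$, the operator $A_\lambda$ maps frequencies of size $\lambda$ to frequencies of size $\lambda$, up to rapidly decreasing errors. Hence, for $r\ge p+l$,
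\begin{equation}\label{LP}
\|A_\lambda\|\ls\lambda^r\quad\Longrightarrow\quad A:\Hc\to\Hl\ \text{ for all }s.
\end{equation}

\section{Sharpness of Theorem \ref{main}}\label{s-sharp}

\subsection{Adapted symplectic coordinates}
Let $\fm$ be the maximal ideal in the ring of germs of real smooth functions at $0\in T^*\R^n$. The indices $e,d$ below are positive multiples of $1/N$, for a fixed even $N$. Call an increasing family of ideals $\cI_e$ \emph{admissible} if $\{\cI_e,\cI_{e'}\}\subset\cI_{e+e'}$, and $\cI_e\subset\fm$ for $e<1$.

\begin{lemma}\label{coords}
Let $\cI_e$ be admissible, let $d\le\frac12$, and suppose that $\cI_e\subset\fm^2$ for $e<d$. There are symplectic coordinates and numbers $d_i\in[d,\frac12]$ with the following property. If $x_i$ has weight $d_i$ and $\xi_i$ has weight $1-d_i$, then every Taylor monomial of every $g\in\cI_e$ has weight at least $1-e$. Given $f\in\cI_d\setminus\fm^2$, one can take $\xi_1=f$ and $d_1=d$.
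\end{lemma}

\begin{proof}
We use induction on $n$, the case $n=0$ being trivial. If $\cI_{1/2}\subset\fm^2$, take all $d_i=\frac12$. Otherwise, after increasing $d$ if necessary, there is an $f\in\cI_d\setminus\fm^2$. Choose Darboux coordinates with $\xi_1=f$, and put
\[
\cJ_e=\sum_{j\ge0}\fm^j\cI_{e+jd}.
\]
Then $\cJ_e\subset\fm$ for $e<1$, and $\cJ_e\subset\fm^2$ for $e<d$ because $2d\le1$. Also $\fm\cJ_{e+d}\subset\cJ_e$.

Let $F\in\cJ_e$, $a\in\fm^j$ and $g\in\cI_{e'+jd}$. We claim that $\{F,a\}g\in\cJ_{e+e'}$. This is clear for $j=0$. If $j\ge1$ and $e\ge d$, the product lies in $\fm^{j-1}\cI_{e'+jd}\subset\cJ_{e'+d}$. If $e<d$, then $F\in\fm^2$, so $\{F,a\}\in\fm^j$ and the product lies in $\cJ_{e'}$. Thus $\{F,ag\}=a\{F,g\}$ modulo $\cJ_{e+e'}$. Applying this in each argument shows that $\cJ_e$ is admissible.

Let $\cJ'_e$ be the restriction of $\cJ_e$ to $\{x_1=\xi_1=0\}$. For $g\in\cJ_e$ and $g'\in\cJ_{e'}$, the bracket of the restrictions is the restriction of
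\[
\{g,g'\}-\p_{\xi_1}g\,\p_{x_1}g'+\p_{x_1}g\,\p_{\xi_1}g'.
\]
Here $\p_{x_1}g'=\{f,g'\}\in\cJ_{e'+d}$, and $\p_{\xi_1}g\in\fm$ if $e<d$. So the second term lies in $\cJ_{e+e'}$, and likewise the third. Hence $\cJ'_e$ satisfies the hypotheses in dimension $n-1$. This provides the remaining coordinates and weights.

Finally write $g\in\cI_e$ as $g|_{\xi_1=0}+\xi_1\tilde g$. The coefficient of $x_1^j$ in the first term lies in $\cJ'_{e+jd}$, so its monomials have weight at least $1-e-jd$. The monomials of the second term have weight at least $1-d$, which suffices if $e\ge d$. If $e<d$, then $\tilde g(0)=0$, and they have weight at least $1$.
\end{proof}

\subsection{A lower bound for the model}

\begin{proposition}\label{lower}
Let $\alpha_1,\alpha_2\in(0,\frac12]$ be rational, with $\alpha_1j_1+\alpha_2j_2\ge1$ on $\cN(c)$. Let $\tau=\lambda^{-\min(\alpha_1,\alpha_2)}$, and let $\e>0$ be small. There are $\psi\in C_0^\infty(\R)$ and $b_0\in C_0^\infty(\Omega)$, independent of $\lambda$, such that for large $\lambda$
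\[
\|T_b\|\gtrsim\lambda^{-(\alpha_1+\alpha_2+\e)/2},\qquad b=\psi(t/\tau')b_0,
\]
both for $\tau'=\tau$ and for $\tau'=1$.
\end{proposition}

\begin{proof}
Taking adjoints if necessary, assume that $\alpha_1\ge\alpha_2$. Give $q_j=\p_t^jq(0,\cdot)$ the weight $\alpha_1+j\alpha_2$. Let $\cI_e$ be the ideal generated by the iterated brackets of the $q_j$ of total weight at most $e$.

We have $q=z_2-z_1$, and $\p_t^jq=-z_{2^j1}$ for $j\ge1$. So such a bracket is a combination of functions $z_w$ with $\alpha\cdot\deg w\le e$. By Lemma \ref{brackets} it vanishes at the base point if $e<1$. Thus Lemma \ref{coords} applies, with $d=\alpha_1$ and $f=q_0$. After conjugating $Q(t)$ by a unitary semiclassical FIO, we may compute in the resulting coordinates, at the cost of an $O(h)$ change in the symbol.

Let $\delta=\lambda^{-\alpha_1-\e}$. A \emph{bump} is a function
\[
(\delta h^{d_2}\cdots h^{d_n})^{-1/2}\,G(x_1/\delta,x_2/h^{d_2},\dots,x_n/h^{d_n}),
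\]
with $G$ in a bounded subset of the Schwartz space. Rescaling shows that operators with symbols in $S(1)$ preserve bumps, and send them to $O(h^\infty)$ if the symbol vanishes near $0$.

Expand $q-\xi_1$ by Taylor's formula, for $|t|\ls\tau$. On a bump, a monomial of $t^jq_j$ with $j\ge1$ contributes $O(\tau h/\delta)$ if it contains $\xi_1$. Otherwise it contributes $O(\tau^jh^{1-\alpha_1-j\alpha_2})=O(\lambda^{-\e}h/\delta)$. Hence, for bumps $v$,
\begin{equation}\label{approx}
\|(\lambda Q(t)-D_{x_1})v\|=o(1/\delta),\qquad|t|\ls\tau.
\end{equation}

Let $U=U(s,t)$ be the unitary propagator, with $D_sU=\lambda Q(s)U$ and $U(t,t)=1$. Let $v$ be the bump with Gaussian $G$. By \eqref{approx} and Duhamel's formula, for each fixed $M$,
\begin{equation}\label{near}
U(s,t)v=v(x_1+s-t,x')+o(1),\qquad|s|\ls\tau,\quad|s-t|\le M\delta.
\end{equation}

For all small $s,t$, Egorov's theorem gives $U^*x_1U-x_1=(s-t)E$. Here $E$ has a symbol in $S(1)$ which is close to $-1$ near $0$. Any bump $v_1$ equals $Ev_1'+O(h^\infty)$ for a bump $v_1'$, so for a second bump $v_2$
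\[
(s-t)\la Uv_1,v_2\ra=\la Uv_1',x_1v_2\ra-\la Ux_1v_1',v_2\ra+O(h^\infty).
\]
Multiplication by $x_1/\delta$ preserves bumps. Using this identity twice, we get
\begin{equation}\label{far}
|\la U(s,t)v,v\ra|\ls\la(s-t)/\delta\ra^{-2}.
\end{equation}

Choose $\psi\ge0$ with small support and $\psi(0)=1$. Put $u_{\tau'}=\int\psi(t/\tau')U(0,t)v\,dt$. Then
\[
\la u_{\tau'},u_\tau\ra=\iint\psi(t/\tau')\psi(s/\tau)\la U(s,t)v,v\ra\,ds\,dt.
\]
Use $s/\tau$ and $(s-t)/\delta$ as variables, and note that $\delta/\tau\to0$. By \eqref{near}, \eqref{far} and dominated convergence, $(\tau\delta)^{-1}\la u_{\tau'},u_\tau\ra$ has a positive limit for both choices of $\tau'$. Therefore $\|u_{\tau'}\|\gtrsim(\tau\delta)^{1/2}$ for both.

Return to the original coordinates. Let $b_0$ be nonzero at the base point and solve the first transport equation for small $t$, so that $V_{b_0}(t)=U(t,0)V_{b_0}(0)+O(h)$. Then $T_b^*v=V_{b_0}(0)^*u_{\tau'}+O(h)$. If the support of $\psi$ is small enough, $V_{b_0}(0)V_{b_0}(0)^*$ is elliptic on the microsupport of $u_{\tau'}$. Since $h\ll(\tau\delta)^{1/2}$, we obtain $\|T_b^*v\|\gtrsim(\tau\delta)^{1/2}$.
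\end{proof}

\subsection{Proof of Theorem \ref{main}(b)}\label{ss-b}
For $l\ge\frac12$, use a pseudodifferential operator of order $p+l$ that is elliptic at $c$.

Let $l<\frac12$ and $l_*=\max(l,-\frac12)$, so that $\gamma(l)=\gamma(l_*)$. For $\gamma'>\gamma(l)$, the polyhedron
\[
\{j_1\le1/(2\gamma'),\quad j_2\le1/(2\gamma'),\quad j_1+j_2\le(\tfrac12-l_*)/\gamma'\}
\]
is disjoint from $\cN(c)$. Separate the two strictly by a line. This gives positive rationals $\alpha_1,\alpha_2$ such that $\alpha\cdot j\ge1$ on $\cN(c)$, while $\alpha\cdot j<1$ at the vertices $(\frac12,-l_*)/\gamma'$ and $(-l_*,\frac12)/\gamma'$. By symmetry assume that $\alpha_1\ge\alpha_2$. Then
\begin{equation}\label{dual}
\tfrac12\alpha_1-l_*\alpha_2<\gamma'.
\end{equation}
If $\alpha_1>\frac12$, replace $\alpha$ by $(\frac12,\min(\frac12,\alpha_1+\alpha_2-\frac12))$. This does not increase the left side of \eqref{dual}. It preserves $\alpha\cdot j\ge1$ at points with positive integer coordinates, and hence on $\cN(c)$.

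Apply Proposition \ref{lower}, with $\tau'=\tau$ if $l>-\frac12$ and $\tau'=1$ otherwise. In \eqref{rep} take
\[
a=\sum_\lambda\lambda^{p+\frac12}(\tau')^{\frac12-l}\,\hat\psi(\tau'\sigma)\,b_0(t,x,\eta/\lambda),
\]
summed over a lacunary sequence. This satisfies the symbol estimates because $l<\frac12$, and it is rapidly decreasing for $|\sigma|\ge|\eta|/2$. The summands have disjoint frequency supports. By \eqref{dual}, for small $\e$,
\[
\|A_\lambda\|\gtrsim\lambda^{p+\frac12+\alpha_2(l_*+\frac12)-(\alpha_1+\alpha_2+\e)/2}\ge\lambda^{p+\frac12-\gamma'}.
\]
So $A$ does not map $\Hc$ to $\Hl$ for any $r<p+\frac12-\gamma'$. \qed

\section{Decompositions by commutators}\label{s-decomp}

In this section $Z_\nu=D_t-Q_\nu(t)$, $\nu=1,2$, where the $Q_\nu(t)$ are any bounded self-adjoint operators on $L^2(\R^n)$ with bounded $t$-derivatives of all orders. We define $Z_w$ as in \eqref{Z}, and assume only that, for some $\lambda\ge1$,
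\begin{equation}\label{hyp}
\|Z_w\|\le N_w\lambda,\qquad|w|\ge2.
\end{equation}
Constants may depend on the $N_w$, but not otherwise on $\lambda$ or the $Q_\nu$.

All the operators below, apart from the square root $L$, preserve $\cD=H^\infty(\R;L^2(\R^n))$, and identities are understood on $\cD$. For $f\in\cD$ put
\[
\|f\|_{\nu,\delta}=\|f\|+\delta\|Z_\nu f\|.
\]
For $|u|\ge2$, let $\cD(u,M)$ be the set of $f\in\cD$ in the spectral subspace $\{|Z_u|\ge M\}$. For $M=0$ this is no restriction. We will often use the consequence of Fourier inversion that
\begin{equation}\label{lip}
\|[\beta(P),B]\|\ls_\beta\|[P,B]\|\qquad(P=P^*,\ \beta\in C_0^\infty).
\end{equation}

\subsection{One step}
Fix $\e\in(0,\frac12)$ and an integer $K\ge1/\e$. Let $0<\delta_1,\delta_2\le\lambda^{-\e}$, and let $0<\rho<1$ and $R\ge1$ be parameters. Put $Y_w=(\rho\delta)^wZ_w$. By \eqref{hyp}, $\|Y_w\|\le N_w$ for $|w|>K$.

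Let $\cW$ consist of the words of length at most $K$ and an extra index $0$, with $Y_0=R$. Define
\[
S=\sum_{w\in\cW}Y_w^2,\qquad L=L_\delta=S^{1/2},\qquad B_{u,v}=Y_uS^{-1}Y_v\quad(u,v\in\cW).
\]
The operator $S$ is a positive multiple of $D_t^2$ plus lower order terms. So it is self-adjoint on $H^2(\R;L^2)$, and $S^{-1}$ preserves $\cD$. Set
\[
\Pi_\nu=\sum_{w\in\cW\text{ beginning with }\nu}B_{w,w}\quad(\nu=1,2),\qquad\Pi_0=1-\Pi_1-\Pi_2.
\]
These operators are self-adjoint.

\begin{lemma}\label{step}
There is an $N_0\ge4$, depending only on $K$, such that for every $\rho$ one can choose $R$, independent of $\lambda$ and $\delta$, so that for $\nu=1,2$:
\begin{enumerate}[(a)]
\item $\|\Pi_\nu\|\le2$ and $\|\Pi_\nu f\|_{\nu,\rho\delta_\nu}\le N_0\rho^{1/2}\|f\|_{\nu,\delta_\nu}$;
\item $\|[Y_w,\Pi_\nu]\|\ls1$ for $w\in\cW$;
\item $\|L\Pi_0\|=\|\Pi_0L\|\ls R$.
\end{enumerate}
\end{lemma}

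The point is that $N_0$ does not depend on $\rho$.

\begin{proof}
{\bf Step 1: commutators.} In this step the bounds are uniform in $\rho$ and $R$. We have $\|L^{-1}\|\le1/R$, and $\|Y_wL^{-1}\|\le1$ for $w\in\cW$. By the Jacobi identity, $[Y_u,Y_v]$ is a fixed linear combination of operators $Y_w$. Hence, for indices in $\cW$,
\[
[Y_u,Y_v]L^{-1}=O(1),\qquad L^{-1}[Y_u,S]L^{-1}=O(1).
\]
Since $[Y_u,S^{-1}]=-S^{-1}[Y_u,S]S^{-1}$, it follows that
\begin{equation}\label{basic}
[Y_w,B_{u,v}]=O(1),\qquad L(B_{u,v}-S^{-1}Y_uY_v)=O(1).
\end{equation}
The first estimate gives (b). The second gives $L(1-\sum_wB_{w,w})=O(1)$, and hence (c), because $\|LB_{0,0}\|\le R$. It also gives
\[
B_{u,v}-B_{v,u}=O(1/R),\qquad\sum_wB_{w,w}=1+O(1/R).
\]

If $B$ is any operator with $[Y_w,B]=O(1)$ for all $w\in\cW$, then $L^{-1}[B,S]L^{-1}=O(1/R)$, and so $[B,B_{u,v}]=O(1/R)$. Thus the $B_{u,v}$ commute with each other up to $O(1/R)$. Finally, we have the exact identities $B_{u,v}^*=B_{v,u}$ and $\sum_wB_{u,w}B_{w,v}=B_{u,v}$.

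{\bf Step 2: symbols.} Let $\mathbb P$ be the projective space of $\R^{\cW}$, embedded in the space of matrices by $\zeta\mapsto(\zeta_u\zeta_v/|\zeta|^2)$. To a fixed noncommutative polynomial $F$ in the $B_{u,v}$, associate the function $\operatorname{sym}F$ on $\mathbb P$ obtained by substituting these entries. We claim that
\begin{equation}\label{transfer}
\|F\|\le\max_{\mathbb P}|\operatorname{sym}F|+o(1)\qquad(R\to\infty),
\end{equation}
uniformly in all the data.

To see this, take any sequence of data with $R\to\infty$, and work in the $C^*$-algebra of bounded sequences of operators modulo null sequences. By Step 1, the $B_{u,v}$ are commuting self-adjoint elements there. Every character of the algebra they generate maps the matrix $(B_{u,v})$ to a real symmetric idempotent of trace one, that is, to a point of $\mathbb P$. So \eqref{transfer} follows from Gelfand's theorem. Applying it to a large constant minus $F$, we also get $\operatorname{Re}F\ge-o(1)$ whenever $\operatorname{sym}F\ge0$.

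Define a nilpotent linear map by $(\cX_\nu\zeta)_w=\zeta_{\nu w}$ for words of length less than $K$, the other components being zero. We also regard it as a vector field on $\mathbb P$. Direct computation gives
\[
i[Y_\nu,B_{u,v}]=B_{\nu u,v}+B_{u,\nu v}-\sum_{w\in\cW}(B_{u,\nu w}B_{w,v}+B_{u,w}B_{\nu w,v}).
\]
Here terms containing the index $\nu0$ vanish, and those containing a word of length $K+1$ are $O(1/R)$. Therefore $i[Y_\nu,F]$ is, up to $O(1/R)$, a polynomial with symbol $\cX_\nu\operatorname{sym}F$.

{\bf Step 3: a positive commutator.} Write $\Pi_\nu=B_{\nu,\nu}+B$. Then
\[
\operatorname{sym}B=\beta:=|\cX_\nu\zeta|^2/|\zeta|^2\le1.
\]
The components of $\zeta(t)=e^{t\cX_\nu}\zeta$ are polynomials of degree less than $K$. Let $\mathcal Z$ be the set of complex zeros of the nonconstant ones. Then
\[
\beta(\zeta(t))\le\min\Big(1,\sum_{\zeta_w(t)\text{ nonconstant}}\Big|\frac{\zeta_w'(t)}{\zeta_w(t)}\Big|^2\Big)\ls_K\min\big(1,\operatorname{dist}(t,\mathcal Z)^{-2}\big).
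\]
Hence $\int_\R\beta(\zeta(t))\,dt\le N_1$, with $N_1$ depending only on $K$. The smooth function
\[
J(\zeta)=\int_0^{1/\rho}(1-\rho t)\,\beta(\zeta(t))\,dt
\]
on $\mathbb P$ satisfies $|J|\le N_1$ and
\[
|\beta+\cX_\nu J|=\rho\int_0^{1/\rho}\beta(\zeta(t))\,dt\le N_1\rho.
\]
Approximate $J$ in $C^1(\mathbb P)$ by the symbol of a polynomial $F$, which depends only on $K$ and $\rho$. By Step 2, for large $R$,
\[
\|F\|\le2N_1,\qquad\|B+i[Y_\nu,F]\|\le2N_1\rho.
\]
Normalize $\|f\|_{\nu,\delta_\nu}=1$, so that $\|f\|\le1$ and $\|Y_\nu f\|\le\rho$. Then
\begin{equation}\label{kato}
\la\Pi_\nu f,f\ra\le\|Y_\nu f\|^2+2N_1\rho+4N_1\|Y_\nu f\|\le(1+6N_1)\rho.
\end{equation}

{\bf Step 4.} The symbol $\varpi$ of $\Pi_\nu$ satisfies $0\le\varpi\le1$ and $|\cX_\nu\varpi|\le4\beta^{1/2}\le4\varpi^{1/2}$. Thus $\varpi^2+(\cX_\nu\varpi)^2\le17\varpi$. By Step 2, for large $R$ we have $\|\Pi_\nu\|\le2$ and
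\[
\|\Pi_\nu f\|^2+\|[Y_\nu,\Pi_\nu]f\|^2\le17\la\Pi_\nu f,f\ra+\rho.
\]
Since $\|Y_\nu\Pi_\nu f\|\le2\rho+\|[Y_\nu,\Pi_\nu]f\|$, part (a) follows from \eqref{kato}.
\end{proof}

\subsection{Iteration}
Now fix $\rho$ so small that $4N_0\le\rho^{-\e}$, and then fix $R$ as in Lemma \ref{step}. From here on constants may depend on both.

\begin{proposition}\label{tree}
Let $0<\delta_1,\delta_2\le\lambda^{-\e}$ and $2\le|u|,|v|\le K$. If $f\in\cD(u,M)$ and $g\in\cD(v,M')$, then
\begin{equation}\label{tree1}
|\la f,g\ra|\ls\sup_{0<\delta'_\nu\le\delta_\nu}\Big(\frac{\delta_1'\delta_2'}{\delta_1\delta_2}\Big)^{\frac12-\e}
\frac{\|f\|_{1,\delta_1}\|g\|_{2,\delta_2}}{1+M(\delta')^u+M'(\delta')^v}.
\end{equation}
There is also a $\theta>0$ such that, for all $f,g\in\cD$,
\begin{equation}\label{tree2}
|\la f,g\ra|\ls\|f\|_{1,\delta_1}\|g\|_{2,\delta_2}^{1-\theta}\|L_\delta^{-1}g\|^\theta.
\end{equation}
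\end{proposition}

\begin{proof}
Normalize $\|f\|_{1,\delta_1}=\|g\|_{2,\delta_2}=1$. We build a binary tree whose nodes $\fn$ carry a scale $\delta_\fn$ and vectors $f_\fn,g_\fn$, starting from $\delta,f,g$. With the $\Pi$'s formed at the scale $\delta_\fn$,
\[
\la f_\fn,g_\fn\ra=\la\Pi_0f_\fn,g_\fn\ra+\la\Pi_1f_\fn,g_\fn\ra+\la f_\fn,\Pi_2g_\fn\ra.
\]
The first child of $\fn$ carries $\Pi_1f_\fn$ and $g_\fn$, and has the first component of its scale multiplied by $\rho$. The second child carries $f_\fn$ and $\Pi_2g_\fn$, and has the second component multiplied by $\rho$.

Put $\varrho=N_0\rho^{1/2}\le\frac14\rho^{\frac12-\e}$. If $\delta_\fn=(\rho^{n_1}\delta_1,\rho^{n_2}\delta_2)$, Lemma \ref{step}(a) gives $\|f_\fn\|\le\varrho^{n_1}$ and $\|g_\fn\|\le\varrho^{n_2}$. Generation $N$ has $2^N$ nodes, and $(2\varrho)^N\to0$. Thus
\begin{equation}\label{series}
\la f,g\ra=\sum_\fn\la\Pi_0f_\fn,g_\fn\ra.
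\end{equation}
Write $L_\fn=L_{\delta_\fn}$. By Lemma \ref{step}(c),
\begin{equation}\label{term}
|\la\Pi_0f_\fn,g_\fn\ra|\ls\min\big(\|L_\fn^{-1}f_\fn\|\,\|g_\fn\|,\ \|f_\fn\|\,\|L_\fn^{-1}g_\fn\|\big).
\end{equation}

Suppose that $M>0$, and let $e_\fn=M\delta_\fn^u\|\chi(Z_u/M)f_\fn\|$. This vanishes at the root, and does not increase on passing to a second child. By \eqref{lip} and Lemma \ref{step}(b),
\[
\|[\chi(Z_u/M),\Pi_1]\|\ls(M\delta_\fn^u)^{-1}.
\]
The word $u$ contains the letter $1$, as otherwise $Z_u=0$ and $f=0$. So at the first child the value of $e$ is at most $2\rho e_\fn+O(\varrho^{n_1})$. Since $2\rho\le\varrho/2$, induction gives $e_\fn\ls\varrho^{n_1}$.

We have $\|L_\fn^{-1}Z_u\|\ls\delta_\fn^{-u}$ and $\|Z_u^{-1}(1-\chi(Z_u/M))\|\ls1/M$. Splitting $f_\fn$ with $\chi(Z_u/M)$, we conclude that
\[
\|L_\fn^{-1}f_\fn\|\ls\varrho^{n_1}(1+M\delta_\fn^u)^{-1}.
\]
This is trivially true for $M=0$, and the same argument applies to $g$. So \eqref{term} is at most a constant times
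\[
4^{-(n_1+n_2)}\rho^{(\frac12-\e)(n_1+n_2)}\,(1+M\delta_\fn^u+M'\delta_\fn^v)^{-1}.
\]
Summing over the tree proves \eqref{tree1}.

For \eqref{tree2}, note that $\|L\phi\|^2=\sum_{w\in\cW}\|Y_w\phi\|^2$. By Lemma \ref{step}(b), $\|L\Pi_2\phi\|\ls\|L\phi\|$, and by duality $\|L^{-1}\Pi_2\phi\|\ls\|L^{-1}\phi\|$. Passing to a child decreases $S$ by at most a factor $\rho^{2K}$. Hence there is an $N_2$ such that generation $N$ contributes
\[
O\big(\min(2^{-N},\,N_2^N\|L_\delta^{-1}g\|)\big)
\]
to \eqref{series}. Summing in $N$ gives \eqref{tree2}.
\end{proof}

\section{Estimates for the model operators}\label{s-model}

We return to the operators \eqref{Z}, which satisfy \eqref{hyp}. Let $b$ be an amplitude at scale $\tau$. For $\|f\|,\|g\|\ls1$ in $L^2(\R^n)$ and a fixed $N\ge2$, put
\begin{equation}\label{FG}
F(t)=\tau^{-1/2}\la t/\tau\ra^NV_b(t)f,\qquad G(t)=\tau^{-1/2}\la t/\tau\ra^{-N}g.
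\end{equation}
By \eqref{evol},
\begin{equation}\label{pair}
\la T_bf,g\ra=\tau\la F,G\ra,\qquad\|F\|_{1,\tau}+\|G\|_{2,\tau}\ls1.
\end{equation}

Suppose that $z_u(c)\ne0$ and $z_v(c)\ne0$, and let $\Omega$ and $c_0>0$ be small. The operator $\chi(Z_u/(2c_0\lambda))$ is pseudodifferential, and its principal symbol vanishes on the microsupport of $V_b$. By \eqref{comp} it maps $F$ to $O(h)$, and so does $\chi(Z_v/(2c_0\lambda))$. Put
\[
F'=F-\chi(Z_u/(2c_0\lambda))F,\qquad G'=G-\chi(Z_v/(2c_0\lambda))G.
\]
Using \eqref{lip}, we obtain
\begin{equation}\label{loc}
\begin{gathered}
\la F,G\ra=\la F',G'\ra+O(h),\qquad F'\in\cD(u,c_0\lambda),\quad G'\in\cD(v,c_0\lambda),\\
\|F'\|_{1,\tau}+\|G'\|_{2,\tau}\ls1.
\end{gathered}
\end{equation}
Only finitely many words $u,v$ will be used: one for each vertex of $\cN(c)$, and those that define the types. So $\Omega$ can be fixed once and for all.

\begin{proposition}\label{decay}
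If $(j_1,j_2)\in\cN(c)$ and $0\le\vartheta<1/(2\max(j_1,j_2))$, then
\[
\|T_b\|\ls\tau\,(\lambda\tau^{j_1+j_2})^{-\vartheta}.
\]
\end{proposition}

\begin{proof}
By \eqref{triv} we may assume that $\lambda\tau^{j_1+j_2}\ge1$. By Lemma \ref{brackets}, there are vertex words $u,v$ such that some convex combination of $\deg u$ and $\deg v$ is at most $(j_1,j_2)$ in each component. Apply \eqref{tree1} to $F',G'$ with $\delta_1=\delta_2=\bar\tau:=\min(\tau,\lambda^{-\e})$.

Write $\delta'=\bar\tau(x_1,x_2)$ with $x_\nu\le1$, and let $\vartheta'=(\frac12-\e)/\max(j_1,j_2)$. The denominator in \eqref{tree1} is at least a constant times
\[
\max\big(1,\lambda\bar\tau^{j_1+j_2}x_1^{j_1}x_2^{j_2}\big)\ge(\lambda\bar\tau^{j_1+j_2})^{\vartheta'}(x_1x_2)^{\frac12-\e}.
\]
Hence $|\la F',G'\ra|\ls(\lambda\bar\tau^{j_1+j_2})^{-\vartheta'}$. For small $\e$ this is at most $(\lambda\tau^{j_1+j_2})^{-\vartheta}$, both when $\bar\tau=\tau$ and when $\bar\tau=\lambda^{-\e}$. The error $O(h)$ in \eqref{loc} is smaller still.
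\end{proof}

The next result is needed only for $l=\frac12$.

\begin{proposition}[Almost orthogonality]\label{orth}
Let $b$ and $\tilde b$ be amplitudes at scales $\tau$ and $\tilde\tau$, where $\tilde\tau\le\tau\le\lambda^{-\e}$. Suppose that $\tilde b$ has the form \eqref{cancel} at scale $\tilde\tau$. Then for some $\theta>0$
\[
\|T_{\tilde b}^*T_b\|+\|T_{\tilde b}T_b^*\|\ls\tau\tilde\tau\,(\tilde\tau/\tau)^\theta.
\]
\end{proposition}

\begin{proof}
By symmetry it suffices to treat $T_{\tilde b}^*T_b$. In \eqref{FG} take $N=K+1$ and $g=\tilde\tau^{-1}T_{\tilde b}g'$, with $\|g'\|=1$. By \eqref{cancel}, an integration by parts and \eqref{comp},
\[
g=-i\int\lambda Q(s)V_{b'}(s)g'\,ds+O(\tilde\tau).
\]
Insert this in $G(t)$, and expand
\[
\lambda Q(s)=\sum_{j<K}\lambda Q^{(j)}(t)\frac{(s-t)^j}{j!}+O(\lambda|s-t|^K).
\]
Let $L=L_{(\tau,\tau)}$. Since $\lambda Q=Z_2-Z_1$ and $\lambda Q^{(j)}=-Z_{2^j1}$ for $j\ge1$, we have $\|L^{-1}\lambda Q^{(j)}\|\ls\tau^{-j-1}$ for $j<K$. Also $\lambda\tau^K\le1$. It follows that
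\[
\|L^{-1}G\|\ls\tau^{-1}\int\la s/\tau\ra^K\|V_{b'}(s)\|\,ds+\tilde\tau\ls\tilde\tau/\tau.
\]
Now apply \eqref{pair} and \eqref{tree2}.
\end{proof}

\section{Endpoint estimates}\label{s-end}

The loss in \eqref{tree1} is a small power of the ratio between the initial and final scales. We remove it by jumping, in one step and with no loss, to a scale near the critical one. In Lemma \ref{jump} and Proposition \ref{two} we work in the general setting of \S\ref{s-decomp}.

\begin{lemma}\label{jump}
Let $P=Z_u/\lambda$ with $|u|\ge2$, or let $P=(Z_2-Z_1)/\lambda$. Put $E=i[Z_\nu,P]$, and let $f\in\cD$ lie in the spectral subspace $\{|E|\ge c_0\}$. For $\beta\in C_0^\infty(\R)$ and $\lambda^{-1/2}\le\sigma\le\tau\le1$,
\[
\|\beta(P/\sigma)f\|_{\nu,\sigma}\ls(\sigma/\tau)^{1/2}\|f\|_{\nu,\tau}.
\]
\end{lemma}

\begin{proof}
By \eqref{hyp} and the Jacobi identity, $E$ and $[Z_\nu,E]$ are $O(1)$, and $[P,E]=O(1/\lambda)$. Duhamel's formula gives $i[Z_\nu,e^{isP}]=is\,e^{isP}E+O(s^2/\lambda)$. By Fourier inversion, if $\Theta'\in C_0^\infty$,
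\begin{equation}\label{expand}
i[Z_\nu,\Theta(P/\sigma)]=\sigma^{-1}\Theta'(P/\sigma)E+O(\lambda^{-1}\sigma^{-2}).
\end{equation}
The error is $O(1)$, and the same formula holds with $E$ on the left.

Normalize $\|f\|_{\nu,\tau}=1$. Write $f=Ef'$, where $f'=\zeta(E)f$ and $\zeta\in C_0^\infty$ equals $1/s$ for $c_0\le|s|\le\|E\|$. By \eqref{lip}, $\|f'\|_{\nu,\tau}\ls1$. With $\Theta'=|\beta|^2$,
\[
i[Z_\nu,E\,\Theta(P/\sigma)]=\sigma^{-1}E\,|\beta|^2(P/\sigma)E+O(1).
\]
Taking the quadratic form at $f'$, we get
\[
\sigma^{-1}\|\beta(P/\sigma)f\|^2\ls\|f'\|^2+\|f'\|\,\|Z_\nu f'\|\ls\tau^{-1}.
\]
The same bound holds for $\beta'$. By \eqref{expand},
\[
\sigma\|Z_\nu\beta(P/\sigma)f\|\ls\sigma/\tau+\|E\beta'(P/\sigma)f\|+\sigma\ls(\sigma/\tau)^{1/2}.\qedhere
\]
\end{proof}

\begin{proposition}\label{two}
Let $1\le k,k'<\infty$, and define $\alpha_1,\alpha_2\in(0,\frac12]$ by
\[
(k+1)\alpha_1+\alpha_2=1=\alpha_1+(k'+1)\alpha_2.
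\]
Alternatively, let $k=k'=0$ and $\alpha_1=\alpha_2=\frac12$. Suppose that $f\in\cD(1^{k+1}2,c_0\lambda)$, $g\in\cD(2^{k'+1}1,c_0\lambda)$ and $\max_\nu\lambda^{-\alpha_\nu}\le\tau\le1$. Then
\[
|\la f,g\ra|\ls\tau^{-1}\lambda^{-(\alpha_1+\alpha_2)/2}\|f\|_{1,\tau}\|g\|_{2,\tau}.
\]
\end{proposition}

\begin{proof}
Normalize $\|f\|_{1,\tau}=\|g\|_{2,\tau}=1$, and let $\beta(s)=\chi(s)-\chi(2s)$.

{\bf The case $k=k'=0$.} Take $P=(Z_2-Z_1)/\lambda$, so that $i[Z_\nu,P]=Z_{12}/\lambda$ for both values of $\nu$. With $\sigma_0=\lambda^{-1/2}$, write
\[
1=\chi(P/\sigma_0)+\sum_\sigma\beta(P/\sigma),\qquad\sigma=2\sigma_0,4\sigma_0,\dots.
\]
Factor $\chi$ as a product of two cutoffs and apply Lemma \ref{jump} to $f$ and to $g$. This shows that the first term contributes $O(\sigma_0/\tau)$ to $\la f,g\ra$.

Next factor $\beta(s)=\beta_1(s)\,s\,\beta_2(s)$ with real $\beta_1,\beta_2\in C_0^\infty$. Then
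\[
|\la\beta(P/\sigma)f,g\ra|=(\lambda\sigma)^{-1}\big|\la(Z_2-Z_1)\beta_1(P/\sigma)f,\beta_2(P/\sigma)g\ra\big|\ls(\lambda\sigma\tau)^{-1}.
\]
Here we moved $Z_2$ to the second factor, and used Lemma \ref{jump} if $\sigma\le\tau$ and \eqref{lip} if $\sigma>\tau$. The sum over $\sigma$ is $O(\tau^{-1}\lambda^{-1/2})$.

{\bf The case $k,k'\ge1$.} Let $u=1^k2$ and $P=Z_u/\lambda$. Let $\sigma_1=\mu_1\lambda^{-\alpha_1}$, where $\mu_1=1,2,4,\dots$ and $\sigma_1\le\tau$. Decompose $f=\sum f_{\mu_1}$, where
\[
f_1=\chi(P/\sigma_1)f,\qquad f_{\mu_1}=\beta(P/\sigma_1)f\quad(\mu_1>1),
\]
except that the remainder $(1-\chi(P/\sigma_1))f$ is added to the last piece. Then
\[
\|f_{\mu_1}\|_{1,\sigma_1}\ls(\sigma_1/\tau)^{1/2},\qquad f_{\mu_1}\in\cD(u,\lambda\sigma_1/4)\ \text{ if }\mu_1>1.
\]
The norm bound follows from Lemma \ref{jump}, and for the last piece from \eqref{lip}. Decompose $g=\sum g_{\mu_2}$ in the same way, using $v=2^{k'}1$ and $\sigma_2=\mu_2\lambda^{-\alpha_2}$.

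Apply \eqref{tree1} to $f_{\mu_1},g_{\mu_2}$ with $\delta_\nu=\min(\sigma_\nu,\lambda^{-\e})$, where $\e<\min_\nu\alpha_\nu$. Since $\sigma_\nu\le1$, we have $\sigma_\nu/\delta_\nu\le\mu_\nu^{\e/\alpha_\nu}$. Writing $\delta'_\nu=x_\nu\lambda^{-\alpha_\nu}$, we obtain
\begin{equation}\label{pieces}
|\la f_{\mu_1},g_{\mu_2}\ra|\ls\tau^{-1}\lambda^{-(\alpha_1+\alpha_2)/2}(\mu_1\mu_2)^{O(\e)}\sup_{x_\nu\le\mu_\nu}\frac{(x_1x_2)^{\frac12-\e}}\Lambda.
\end{equation}
Here
\[
\Lambda=1+\mu_1x_1^kx_2+\mu_2x_1x_2^{k'},
\]
and the term containing $\mu_\nu$ is omitted if $\mu_\nu=1$.

We claim that $x_1x_2\le\Lambda(\mu_1\mu_2)^{-c_1}$ for some $c_1>0$ depending only on $k,k'$. This is clear if $\mu_1=\mu_2=1$. If $\mu_1=1<\mu_2$, then $x_1\le1$, so $\Lambda\ge\mu_2(x_1x_2)^{k'}$, and the claim follows because $\Lambda\ge1$. The case $\mu_2=1<\mu_1$ is symmetric.

If both exceed $1$, then $x_\nu\le\mu_\nu$ gives
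\[
\Lambda\ge\mu_1^{1/2}x_1^{k+\frac12}x_2,\qquad\Lambda\ge\mu_2^{1/2}x_1x_2^{k'+\frac12}.
\]
Choose $\theta\in(0,1)$ with $\theta(k-\frac12)=(1-\theta)(k'-\frac12)$. The weighted geometric mean of these inequalities is $\Lambda\ge\mu_1^{\theta/2}\mu_2^{(1-\theta)/2}(x_1x_2)^d$ with $d\ge1$. This proves the claim.

The supremum in \eqref{pieces} is therefore at most $(\mu_1\mu_2)^{-c_1(\frac12-\e)}$. For small $\e$ we can sum over $\mu_1$ and $\mu_2$.
\end{proof}

\begin{corollary}\label{endpoint}
If the types of $C_\varphi$ at $c$ are at most $(k,k')$, and $b$ is an amplitude at scale $\tau$, then
\[
\|T_b\|\ls\min\big\{\tau,\ \lambda^{-\frac1{2k+2}}\tau^{\frac k{2k+2}},\ \lambda^{\kappa-\frac12}\big\}.
\]
\end{corollary}

\begin{proof}
The first bound is \eqref{triv}, and the second can be written $\tau(\lambda\tau^{k+2})^{-1/(2k+2)}$. If $\fd(c)\ne0$, the second and third follow from Proposition \ref{decay} at the point $(1,1)$. Otherwise both types are at least one. The minimum is nondecreasing in $k$ and $k'$. So, taking adjoints if necessary, we may assume that $\pi_R$ has type exactly $k$ and $\pi_L$ has type exactly $k'\ge k$.

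{\bf The second bound.} With $F$ as in \eqref{FG} and $N=2$,
\[
\|T_bf\|^2=\tau\int\la\varsigma_sF,F(\cdot+s)\ra\,ds,\qquad\varsigma_s(t)=\la t/\tau\ra^{-2}\la(t+s)/\tau\ra^{-2}.
\]
Only small $s$ occur, and $|\varsigma_s|+\tau|\varsigma_s'|\ls\la s/\tau\ra^{-2}$. Consider the new pair
\[
\tilde Z_1=D_t-\lambda Q(t),\qquad\tilde Z_2=D_t-\lambda Q(t+s).
\]
For the norms defined by this pair, $\|\varsigma_sF\|_{1,\tau}\ls\la s/\tau\ra^{-2}$ and $\|F(\cdot+s)\|_{2,\tau}\ls1$.

We have $\tilde Z_2-\tilde Z_1=-\lambda s(z_{12}+O(|s|))^W$. So for $|w|\ge2$, the operator $\tilde Z_w/(\lambda s)$ has a symbol bounded in $S(1)$, and \eqref{hyp} holds with $\lambda|s|$ in place of $\lambda$. For $w=1^k2$ and $w=2^k1$ this symbol is $\mp z_{1^{k+1}2}+O(|s|+h)$. By Lemma \ref{brackets} it is bounded away from zero on the microsupport of $V_b$.

We can therefore localize as in \eqref{loc}, and apply Proposition \ref{two} with both indices equal to $k-1$. Then $\alpha_1=\alpha_2=1/(k+1)$, and
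\[
\tau|\la\varsigma_sF,F(\cdot+s)\ra|\ls\la s/\tau\ra^{-2}(\lambda|s|)^{-1/(k+1)}.
\]
The proposition requires $\tau\ge(\lambda|s|)^{-1/(k+1)}$, but otherwise this inequality follows from the Cauchy--Schwarz inequality. Since $k\ge1$, integration in $s$ gives $\|T_b\|^2\ls\tau(\lambda\tau)^{-1/(k+1)}$.

{\bf The third bound.} For $k'=\infty$ it follows from the second. For $k'<\infty$, the exponents of Proposition \ref{two} are $\alpha_1=2\kappa/k$ and $\alpha_2=2\kappa/k'\le\alpha_1$, and $(\alpha_1+\alpha_2)/2=\frac12-\kappa$. If $\tau\ge\lambda^{-\alpha_2}$, combine that proposition with \eqref{pair} and \eqref{loc}. If $\tau<\lambda^{-\alpha_2}$, use the second bound, which increases with $\tau$ and equals $\lambda^{\kappa-\frac12}$ at $\tau=\lambda^{-\alpha_2}$.
\end{proof}

\section{Proofs of the theorems}\label{s-proofs}

\subsection{Proof of Theorem \ref{main}(a),(c)}
Since $r_c\ge p+l$, it suffices by \eqref{dyadic} and \eqref{LP} to estimate
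\[
\Sigma_\lambda=\Big\|\sum_{\lambda^{-1}\ls\tau\le1}\tau^{-l-\frac12}T_{b_\tau}\Big\|.
\]
The trivial bound \eqref{triv} gives $\Sigma_\lambda\ls\lambda^{l-\frac12}$ for $l>\frac12$. It gives $\Sigma_\lambda\ls1+\log\lambda$ for $l=\frac12$, and $\Sigma_\lambda\ls1$ for $l<\frac12$. This proves (a) when $l\ge\frac12$ or $\cN(c)$ is empty, and (c) when $l>\frac12$.

Let $l<\frac12$ and $(j_1,j_2)\in\cN(c)$. Take $\vartheta<1/(2\max(j_1,j_2))$ different from $\vartheta_0=(\frac12-l)/(j_1+j_2)$. By Proposition \ref{decay},
\[
\Sigma_\lambda\ls\sum_\tau\tau^{\frac12-l}\min\big(1,(\lambda\tau^{j_1+j_2})^{-\vartheta}\big)\ls\lambda^{-\min(\vartheta,\vartheta_0)}.
\]
Choosing the point that attains \eqref{gamma} proves (a). The condition on $l$ in (c) says exactly that $\vartheta_0<1/(2\max(j_1,j_2))$. Then we can take $\vartheta>\vartheta_0$, and $\vartheta_0=(\frac12-l)/m=\gamma(l)$. This proves (c) for $l<\frac12$.

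Finally let $l=\frac12$, with $\cN(c)$ nonempty. By Proposition \ref{decay}, the terms with $\tau\ge\lambda^{-1/m}$ have norms $O((\lambda\tau^m)^{-\vartheta})$ for some $\vartheta>0$, so their sum is bounded. The sum of the remaining terms is bounded by \eqref{cancel}, Proposition \ref{orth} and the Cotlar--Stein lemma. \qed

\subsection{Proof of Theorem \ref{types}}
For $l\ge\frac12$ use Theorem \ref{main}(c). For $l<\frac12$, insert Corollary \ref{endpoint} in $\Sigma_\lambda$. The three bounds apply, in order, on the ranges separated by
\[
\tau_1=\lambda^{-1/(k+2)}\le\tau_2=\lambda^{-2\kappa/k'}.
\]
On these ranges the summands are geometric in $\tau$, with exponents
\[
\tfrac12-l,\qquad-l-\tfrac1{2k+2},\qquad-l-\tfrac12.
\]
So the sum is controlled by the term $\tau=1$ if $l<-\frac12$, by the term $\tau_2$ if $-\frac12<l<-\frac1{2k+2}$, and by the term $\tau_1$ if $-\frac1{2k+2}<l<\frac12$. These terms give the stated values of $r$.

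At $l=-\frac12$ the third range produces a factor $\log\lambda$, unless $\tau_2=1$, which means $k'=\infty$. At $l=-\frac1{2k+2}$ the second range does so, unless $\tau_1=\tau_2$, which means $k=k'$. \qed

\subsection{Proof of Theorem \ref{osc}}
Take the given point to be the origin. We may assume that $\operatorname{rank}\Phi_{xy}=n-1$ there, since otherwise $t_c=1$ and the norm has the classical size $\lambda^{-n/2}$ \cite{Ho1}. After relabeling, $\det\Phi_{x'y'}\ne0$, where $x=(x',x_n)$ and $y=(y',y_n)$. Put
\[
\varphi(t,x,y)=\Phi(x,y)+\tfrac12(t-x_n+y_n)^2.
\]
At the origin $\det\varphi_{xy}=-\det\Phi_{x'y'}\ne0$. So \eqref{phase} holds, and $C_\varphi$ is the canonical relation of $\Phi$.

For an amplitude $b$ at scale $1$, we have $T_b=\lambda^{(n-1)/2}\mathcal T_\lambda$, where $\mathcal T_\lambda$ has the amplitude
\[
a_\lambda(x,y)=\lambda^{1/2}\int e^{i\lambda s^2/2}\,b(s+x_n-y_n,x,y)\,ds.
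\]
By stationary phase, $a_\lambda$ is bounded in $C_0^\infty$.

Given $a$, take $b=a(x,y)\chi((t-x_n+y_n)/\e_0)$ with $\e_0$ small. Then $a_\lambda$ is $a$ times a number that has a nonzero limit as $\lambda\to\infty$. The upper bound in (a) now follows from Proposition \ref{decay} at the point $(t_c,t_c)$, or from \eqref{triv} if $t_c=\infty$. Part (b) follows from Corollary \ref{endpoint}. In both cases we take $\tau=1$.

For the lower bound, note that $\gamma(-\frac12)=1/(2t_c)$. For any $\gamma'>1/(2t_c)$, \S\ref{ss-b} and Proposition \ref{lower} give a fixed $b$ with $\|T_b\|\gtrsim\lambda^{-\gamma'}$. Since the $a_\lambda$ are bounded in $C_0^\infty$, the uniform boundedness principle shows that a larger decay exponent cannot hold for every amplitude. \qed

\end{document}
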